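\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\bX}{\mathbb X}
\newcommand{\bM}{\mathbb M}
\newcommand{\cc}{\mathsf c}
\newcommand{\gch}{\mathrm{gch}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Lie}{\mathrm{Lie}\,}

\title{Kostka polynomials of periodically graded Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\g=\bigoplus_{j\in\Z/m}\g_j$ be a graded reductive Lie algebra, and let a connected group $G$ with Lie algebra $\g_0$ act on $\g_1$. We order the irreducible $G$-modules by their Casimir eigenvalues and prove that the Lusztig--Shoji algorithm for $\Sym\,\g_1$ produces polynomials with non-negative coefficients. They are the graded multiplicities of a homologically orthogonal family of equivariant modules. For $m=1$ they are Lusztig's $q$-analogues of weight multiplicities. We deduce these statements from a finer positivity theorem, a factorization according to slopes, which appears to be new even for $m=1$. Among the irreducible representations of semisimple groups, the finer positivity holds exactly for those that come from gradings.
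\end{abstract}

\section*{Introduction}
Kostka--Foulkes polynomials can be read off from the adjoint representation of a reductive group. Its symmetric algebra defines a pairing on characters, the Hall--Littlewood polynomials diagonalize this pairing, and the transition matrix consists of Lusztig's $q$-analogues of weight multiplicities (\cite{Lus83,Kat82,Mac00}). Their coefficients are non-negative because they count multiplicities in modules of sections on the cotangent bundle of the flag variety (\cite{Hes80,Bro93}). These modules satisfy strong homological orthogonality relations (\cite{Bez03}).

A second instance comes from the complex reflection group $G(\ell,1,n)$. Shoji \cite{Sho04} defined its Kostka polynomials for limit symbols by the same kind of diagonalization, known as the Lusztig--Shoji algorithm. One of his two families is realized on the representation space of the cyclic quiver (\cite{FI18,Hu18,Sho18}). Kato \cite{Kat24} realized both families by homologically orthogonal modules, and so proved that both are positive.

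The adjoint representation and the cyclic quiver are both \emph{$\theta$-representations} in the sense of Vinberg \cite{Vin76}: each is the degree one part of a periodic grading of a reductive Lie algebra. This class also contains the isotropy representations of all symmetric spaces (\cite{KR71}), and exceptional cases such as $\wedge^3\C^9$ and $\C^5\otimes\wedge^2\C^5$. For a general $\theta$-representation, Vinberg's freeness theorem provides the harmonic polynomials, and Panyushev \cite{Pan10} proved positivity of partition function formulas at sufficiently dominant weights. To our knowledge no complete family of Kostka polynomials was available (cf.\ \cite[\S1.1]{Hea18}).

In this paper we construct such a family for every $\theta$-representation $(G,V)$. Let $\bX^+$ be the set of dominant weights of $G$, and let $L_\la$ be the irreducible module of highest weight $\la$. Fix a real weight $s$ that is invariant under the Weyl group, and put
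$$\cc(\la):=\tfrac12|\la+\rho+s|^2,\qquad \Omega_{\mu,\la}:=\sum_{d\ge0}q^d\,[\Sym^dV\otimes L_\la:L_\mu].$$

\begin{fthm}[$\doteq$ Corollary \ref{cor:kostka}]\label{f:pos}
Let $K^\pm$ and $\Lambda$ be the unique matrices indexed by $\bX^+$ such that
$$K^+\cdot\Lambda\cdot{}^{\mathtt t}K^-=\Omega,$$
$K^\pm_{\mu,\la}=\delta_{\mu,\la}$ when $\cc(\mu)\le\cc(\la)$, and $\Lambda_{\mu,\la}=0$ when $\cc(\mu)\neq\cc(\la)$. Then
$$K^\pm_{\mu,\la}\in\Z_{\ge0}[q]\qquad\text{and}\qquad\Lambda_{\mu,\la}\in\Z_{\ge0}[\![q]\!].$$
\end{fthm}

The polynomials $K^\pm$ are graded multiplicities of modules, and these modules belong to a family with one real parameter. For $\ka\in\R$, let $M^\ka_\la$ be the quotient of $\Sym\,V\otimes L_\la$ by the submodule generated by all copies of $L_\mu$ in degrees $d>0$ with $\cc(\mu)\le\cc(\la)+\ka d$. For $\ka=0$ this imitates the definition of the trace modules in \cite{Kat15}.

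\begin{fthm}[$\doteq$ Theorem \ref{thm:van} + Corollaries \ref{cor:kostka} and \ref{cor:orth}]\label{f:van}
If $p>0$ and $L_\mu$ occurs in degree $d$ of $\mathrm{Tor}_p^{\Sym V}(\C,M^\ka_\la)$, then $\cc(\mu)\le\cc(\la)+\ka d$. The graded multiplicity of $L_\mu$ in $M^0_\la$ is $K^+_{\mu,\la}$, and
$$\mathrm{ext}^\bullet(M^0_\la,M^0_\mu)=0\qquad\text{whenever}\quad\cc(\la)<\cc(\mu).$$
\end{fthm}

Varying $\ka$ leads to a stronger form of positivity. A \emph{convex chain} from $\la$ to $\mu$ is a sequence $\la=\la_0,\ldots,\la_r=\mu$ in $\bX^+$, with positive integers $d_1,\ldots,d_r$, whose \emph{slopes} $(\cc(\la_i)-\cc(\la_{i-1}))/d_i$ strictly increase with $i$. For any representation $V$ there are unique integers $n_d(\mu,\la)$, which we call the \emph{slope multiplicities}, such that
\begin{equation}\label{eq:chain}
\Omega_{\mu,\la}=\sum_{\text{convex chains}}\ \prod_{i=1}^r n_{d_i}(\la_i,\la_{i-1})\,q^{d_i}.\tag{$*$}
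\end{equation}

\begin{fthm}[$\doteq$ Theorem \ref{thm:slope}]\label{f:slope}
The slope multiplicities of a $\theta$-representation are non-negative. The graded multiplicity of $L_\mu$ in $M^\ka_\la$ is the part of the sum \eqref{eq:chain} over the chains whose slopes all exceed $\ka$. For $\ka<\ka'$, the module $M^\ka_\la$ is filtered, in every bounded range of degrees, by grading shifts of the modules $M^{\ka'}_\mu$.
\end{fthm}

For the adjoint representation of any type, this gives a family of bases that runs from the dual Hall--Littlewood polynomials ($\ka=0$) to the Weyl characters ($\ka=+\infty$), in which each basis expands positively in every later one. The $k$-Schur functions \cite{LLM03} and the pre-canonical bases \cite{LPP22} are interpolations of a similar kind, but they are defined differently. Our last result shows that $\theta$-representations are the natural limit of the theory.

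\begin{fthm}[$\doteq$ Theorem \ref{thm:char}]\label{f:char}
Let $G$ be semisimple, and let $V$ be an irreducible representation with finite kernel. The slope multiplicities are non-negative for some choice of invariant form if and only if there is a periodically graded simple Lie algebra $\g$ with $\Lie G\cong[\g_0,\g_0]$ and $V\cong\g_1$.
\end{fthm}

The proof of Theorem \ref{f:van} uses neither geometry nor a classification. The only input from the grading is that the split Casimir operator is non-positive on $\wedge^2V$. This inequality goes back to Kostant \cite{Kos65} (see also \cite{GL76,Pan01}), as does the comparison of a Laplacian with a Casimir operator (\cite{Kos61}). The new step is to construct a Hermitian form on $M^\ka_\la$, one degree at a time, for which the Koszul Laplacian dominates a shift of the Casimir operator. The induction passes a spectral bound between adjacent homological degrees, in the spirit of Garland's method \cite{Gar73}.

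Other truncations of equivariant modules over symmetric algebras are studied in \cite{CG09} and, at the level of derived categories, in \cite{SV21}. For symmetric spaces, the idea of ordering irreducible modules by a norm is due to Vogan \cite{Vog79}, who uses $|\la+2\rho|$. The formal shape of \eqref{eq:chain} is that of a Harder--Narasimhan recursion (\cite{Rei03}).

Two limitations should be stated. We obtain a closed formula for $K^+$ only under a condition on $\la$ (Proposition \ref{prop:geom}); such a formula fails in general (\S\ref{ss:quartic}). Also, for the cyclic quiver our order is not the order of limit symbols, so the results of \cite{Kat24} are not a special case of ours.

Section one fixes notation and proves the Casimir inequality. Section two proves the vanishing statement in Theorem \ref{f:van}. Section three derives the remaining results from it, and section four contains examples.

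\section{Preliminaries}
The ground field is $\C$. Let $G$ be a connected reductive group with weight lattice $\bX$, Weyl group $W$ and a maximal compact subgroup $G_c$. Let $B$ be the Borel subgroup of negative roots, and let $\rho$ be the half sum of the positive roots. We write $\la^*$ for the highest weight of $L_\la^*$. Every Hermitian form below is positive definite and $G_c$-invariant.

\subsection{The Casimir inequality}
By an \emph{invariant form} we mean an invariant symmetric bilinear form $(\,,)$ on $\Lie G$ that is negative definite on $\Lie G_c$. Fix one. It induces a Euclidean norm on $\bX\otimes\R$. Fix $s\in(\bX\otimes\R)^W$, and define $\cc(\gamma):=\frac12|\gamma+\rho+s|^2$ for all $\gamma\in\bX$. We have $\cc(w(\gamma+\rho)-\rho)=\cc(\gamma)$ for $w\in W$, and each set $\{\la\in\bX^+\mid\cc(\la)\le a\}$ is finite.

For a finite-dimensional $G$-module $N$, let $\cc_N$ be the operator that acts by $\cc(\la)$ on the $L_\la$-isotypic component. It is self-adjoint for every Hermitian form. Let $\{X_a\}$ be an orthonormal basis of $\Lie G$, and regard $s$ as a central element of $\Lie G$. Then $\cc_N=\cc(0)+\frac12\sum_aX_a^2+s$. Hence
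\begin{equation}\label{eq:split}
\cc_{N\otimes N'}=\cc_N\otimes1+1\otimes\cc_{N'}-\cc(0)+\tau,\qquad\text{where}\quad\tau:=\sum_aX_a\otimes X_a.
\end{equation}
We say that a finite-dimensional $G$-module $V$ satisfies the \emph{Casimir inequality} if all eigenvalues of $\tau$ on $\wedge^2V\subset V\otimes V$ are non-positive. This condition does not involve $s$.

\subsection{$\theta$-representations}
Let $\g$ be a reductive Lie algebra with a compact real form $\g_c$ and an invariant symmetric bilinear form that is negative definite on $\g_c$. Let $\theta$ be an automorphism of finite order $m$ that preserves $\g_c$ and the form. If $\g$ is semisimple, every automorphism of finite order preserves some $\g_c$ and the Killing form. Let $\g_j$ be the eigenspace of $\theta$ with eigenvalue $e^{2\pi j\sqrt{-1}/m}$.

Take $G$ with $\Lie G=\g_0$ and $\Lie G_c=\g_0\cap\g_c$, such that the adjoint action of $\g_0$ on $V:=\g_1$ integrates to $G$. We call $(G,V)$ a \emph{$\theta$-representation}, and we give $\Lie G$ the restricted form.

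\begin{lem}[cf.\ \cite{Kos65,GL76,Pan01}]\label{lem:cas}
Every $\theta$-representation satisfies the Casimir inequality.
\end{lem}

\begin{proof}
Let $u\mapsto u^*$ be minus the conjugation of $\g$ with respect to $\g_c$. It maps $\g_j$ to $\g_{-j}$ and satisfies $[u,v]^*=[v^*,u^*]$. The formula $\langle u,v\rangle:=(u,v^*)$ defines a Hermitian form on $\g$. For $u,v,u',v'\in\g_1$ we have $\langle[X_a,u],u'\rangle=(X_a,[u,u'^*])$ and $[u,u'^*]\in\g_0$. Therefore
\begin{align*}
\langle\tau(u\otimes v-v\otimes u),u'\otimes v'\rangle&=([u,u'^*],[v,v'^*])-([v,u'^*],[u,v'^*])\\
&=([u,v],[u'^*,v'^*])=-\langle[u,v],[u',v']\rangle.
\end{align*}
The second equality is the Jacobi identity combined with the invariance of the form. Thus $2\tau=-b^*b$ on $\wedge^2V$, where $b\colon V\otimes V\to\g$ is the bracket.
\end{proof}

\subsection{Graded modules}
Let $V$ be any finite-dimensional $G$-module, and put $S:=\Sym\,V$ with $\deg V=1$. A \emph{module} means a finitely generated graded $G$-equivariant $S$-module. We define the shift by $M\langle d\rangle_i:=M_{i-d}$, and we write $\mathrm{ext}^\bullet(M,N):=\bigoplus_d\mathrm{Ext}^\bullet(M,N\langle d\rangle)$, where $\mathrm{Ext}$ is taken in this category.

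A pair $(\mu,d)$ is a \emph{constituent} of a graded $G$-module $M$ if $L_\mu$ occurs in $M_d$. We put
$$[M:L_\mu]_q:=\sum_dq^d[M_d:L_\mu],\qquad\gch M:=\sum_\mu[M:L_\mu]_q\,[L_\mu].$$
The module $P_\la:=S\otimes L_\la$ is projective, and $\Omega_{\mu,\la}=[P_\la:L_\mu]_q$.

The Koszul homology $H_p(M):=\mathrm{Tor}^S_p(\C,M)$ is computed by the complex $(\wedge^\bullet V\otimes M,\partial)$, in which $\wedge^pV\otimes M_j$ has degree $p+j$. The minimal projective resolution of $M$ is finite, and its terms are $S\otimes H_p(M)$. In particular,
\begin{equation}\label{eq:euler}
\gch M=\sum_{p,\mu}(-1)^p[H_p(M):L_\mu]_q\,\gch P_\mu.
\end{equation}

\begin{lem}\label{lem:uniq}
Let $\Sigma\subset\bX^+\times\Z_{\ge0}$. Let $f=\sum_{(\mu,d)\in\Sigma}a_{\mu,d}\,q^d\,\gch P_\mu$, where $a_{\mu,d}\in\Z$ and only finitely many $a_{\mu,d}$ are non-zero for each $d$. If the coefficient of $q^d[L_\mu]$ in $f$ vanishes for every $(\mu,d)\in\Sigma$, then $f=0$.
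\end{lem}

\begin{proof}
If $a_{\mu,d}\ne0$ with $d$ minimal, then $a_{\mu,d}$ is the coefficient of $q^d[L_\mu]$ in $f$.
\end{proof}

For $\la\in\bX^+$ and $\ka\in\R$, we define two quotients of $P_\la$:
\begin{itemize}
\item $M^\ka_\la$ is the quotient by the submodule generated by the isotypic components $(\mu,d)$ with $d>0$ and $\cc(\mu)\le\cc(\la)+\ka d$;
\item $\bM^\ka_\la$ is the quotient by the submodule generated by the isotypic components $(\mu,d)$ with $d>0$ and $\cc(\mu)<\cc(\la)+\ka d$.
\end{itemize}
We also put $M^{-\infty}_\la:=P_\la$. We call $(\cc(\mu)-\cc(\la))/d$ the \emph{slope} of $(\mu,d)$ relative to $\la$.

\begin{lem}\label{lem:step}
Fix $\la$ and $N\ge0$. The truncation of $M^\ka_\la$ to degrees $\le N$ is a right continuous step function of $\ka$ with finitely many jumps. Its left limit at $\ka$ is the truncation of $\bM^\ka_\la$. It equals the truncation of $P_\la$ for $\ka\ll0$, and it equals $L_\la$ for $\ka\gg0$.
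\end{lem}

\begin{proof}
The module $P_\la$ has finitely many constituents in degrees $1,\ldots,N$. The truncation of $M^\ka_\la$ depends only on which of them have slope $\le\ka$, and that of $\bM^\ka_\la$ on which of them have slope $<\ka$.
\end{proof}

\subsection{The Lusztig--Shoji algorithm and slopes}
The following is the usual Gaussian elimination (cf.\ \cite[Theorem 2.10]{Kat15}).

\begin{lem}\label{lem:LS}
There are unique matrices $K^\pm,\Lambda$ over $\Z[\![q]\!]$ such that
\begin{equation}\label{eq:LS}
K^+\cdot\Lambda\cdot{}^{\mathtt t}K^-=\Omega,
\end{equation}
$K^\pm_{\mu,\la}=\delta_{\mu,\la}$ when $\cc(\mu)\le\cc(\la)$, and $\Lambda_{\mu,\la}=0$ when $\cc(\mu)\ne\cc(\la)$.
\end{lem}

\begin{proof}
The entries of \eqref{eq:LS} indexed by the finite set $\{\cc\le a\}$ involve only unknowns indexed by that set. Since $\Omega\equiv1\bmod q$, all finite principal submatrices of $\Omega$ are invertible over $\Z[\![q]\!]$. Hence block elimination in the order of increasing $\cc$ has exactly one solution.
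\end{proof}

In \eqref{eq:chain} we include the chain with $r=0$, which contributes $\delta_{\mu,\la}$. The coefficient of $q^d$ on the right side of \eqref{eq:chain} is $n_d(\mu,\la)$ plus an expression in the $n_{d'}$ with $d'<d$. So \eqref{eq:chain} defines the slope multiplicities by induction on $d$. The same induction shows that, for fixed $\la$ and $d$, only finitely many $n_d(\mu,\la)$ are non-zero.

\section{A vanishing theorem for Koszul homology}
In this section we assume that $V$ satisfies the Casimir inequality. We fix $\la\in\bX^+$, $\ka\in\R$ and a Hermitian form on $V$, and we put $M:=M^\ka_\la$.

\begin{thm}\label{thm:van}
For $p>0$, every constituent $(\mu,d)$ of $H_p(M)$ satisfies $\cc(\mu)\le\cc(\la)+\ka d$.
\end{thm}

For a module $N$, we define an operator on $\wedge^pV\otimes N_j$ by
$$D_p:=\cc_{\wedge^pV\otimes N_j}-\cc(\la)-\ka(p+j).$$
These operators commute with $\partial$. For $N=M$, the operator $D_0$ is zero on $M_0$, and it has positive eigenvalues on $M_j$ for $j>0$. The theorem says that $D_p$ has no positive eigenvalue on $H_p(M)$ for $p>0$.

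\begin{lem}\label{lem:pres}
Let $d>0$, and let $Q$ be the cokernel of $\partial\colon\wedge^2V\otimes M_{d-2}\to V\otimes M_{d-1}$. The action map $Q\to M_d$ kills the part of $Q$ where $D_1\le0$, and it is an isomorphism on the part where $D_1>0$.
\end{lem}

\begin{proof}
The module $M$ is generated in degree zero, so we have an exact sequence
$$0\to H_1(M)_d\to Q\to M_d\to0.$$
Write $M=P_\la/J$. Since $J\subset VP_\la$, we have $H_1(M)\cong J/VJ$. This space is spanned by the images of the defining generators of $J$. Hence $D_1\le0$ on $H_1(M)$, whereas $D_0>0$ on $M_d$.
\end{proof}

Suppose that $N$ carries a Hermitian form for which different degrees are orthogonal. Let $\{e_i\}$ be an orthonormal basis of $V$, and let $x_i$ be the action of $e_i$ on $N$. Let $\varepsilon_i$ be the exterior multiplication by $e_i$, and let $\iota_i$ be its adjoint. Then $\partial=\sum_i\iota_i\otimes x_i$. We write $\square_p$ for the Laplacian $\partial\partial^*+\partial^*\partial$ on $\wedge^pV\otimes N$. From $\iota_i\varepsilon_k+\varepsilon_k\iota_i=\delta_{i,k}$ we get
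\begin{equation}\label{eq:lap}
\square_p=1\otimes\sum_ix_ix_i^*+\sum_{i,k}\varepsilon_k\iota_i\otimes(x_k^*x_i-x_ix_k^*).
\end{equation}
On $\wedge^pV\otimes N_j$ this operator involves only the forms on $N_{j-1}$, $N_j$ and $N_{j+1}$. For $p=0$ it involves only those on $N_{j-1}$ and $N_j$.

\begin{lem}\label{lem:boch}
Fix $j$. If $\square_0=D_0$ on $N_j$ and $\square_1\ge D_1$ on $V\otimes N_j$, then $\square_p\ge D_p$ on $\wedge^pV\otimes N_j$ for every $p$.
\end{lem}

\begin{proof}
An operator on $V\otimes N_j$ has a unique expression $T=\sum_{i,k}\varepsilon_k\iota_i\otimes T_{ki}$. Let $T^{[p]}$ be the operator on $\wedge^pV\otimes N_j$ given by the same expression. If we regard $\wedge^pV$ as a subspace of $V^{\otimes p}$, then $T^{[p]}$ is the restriction of $\sum_{t=1}^pT_{(t)}$, where $T_{(t)}$ acts on the $t$-th factor and on $N_j$. In particular, $T\ge0$ implies $T^{[p]}\ge0$.

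We write $\square_0$ and $D_0$ also for $1\otimes\square_0$ and $1\otimes D_0$. By \eqref{eq:lap}, and by repeated use of \eqref{eq:split}, we have
\begin{align*}
\square_p&=\square_0+(\square_1-\square_0)^{[p]},\\
D_p&=D_0+(D_1-D_0)^{[p]}+\sum_{1\le t<t'\le p}\tau_{t,t'}.
\end{align*}
Here $\tau_{t,t'}$ denotes $\tau$ acting on the factors $t$ and $t'$ of $V^{\otimes p}$. Since $\square_0=D_0$, subtraction gives
$$\square_p-D_p=(\square_1-D_1)^{[p]}-\sum_{t<t'}\tau_{t,t'}.$$
An element $v$ of $\wedge^pV\otimes N_j$ is antisymmetric in the factors $t$ and $t'$. So the Casimir inequality gives $\langle\tau_{t,t'}v,v\rangle\le0$, and the assertion follows.
\end{proof}

\begin{prop}\label{prop:metric}
There are Hermitian forms on the spaces $M_j$ such that $\square_0=D_0$ on $M$ and $\square_1\ge D_1$ on $V\otimes M$.
\end{prop}

\begin{proof}
By induction on $d$, we choose forms on $M_0,\ldots,M_d$ such that
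\begin{equation}\label{eq:ind}
\square_0=D_0\ \text{ on }M_j\ \ (j\le d),\qquad\square_1\ge D_1\ \text{ on }V\otimes M_j\ \ (j\le d-1).
\end{equation}
By the observation after \eqref{eq:lap}, these conditions are not affected by later choices. For $d=0$ any form will do, since $\square_0$ and $D_0$ both vanish on $M_0$.

Let $d>0$, and assume \eqref{eq:ind} for $d-1$. Lemma \ref{lem:boch}, applied to $N=M/M_{\ge d}$ and $j=d-2$, gives
\begin{equation}\label{eq:two}
\square_2\ge D_2\qquad\text{on }\wedge^2V\otimes M_{d-2}.
\end{equation}
(This space is zero if $d=1$.) Consider the maps
$$\wedge^2V\otimes M_{d-2}\xrightarrow{\ \partial_2\ }V\otimes M_{d-1}\xrightarrow{\ \partial_1\ }M_d.$$
The middle term has an orthogonal $G$-stable decomposition $I\oplus E^+\oplus E^-$, in which $I=\mathrm{Im}\,\partial_2$, $D_1>0$ on $E^+$, and $D_1\le0$ on $E^-$. By Lemma \ref{lem:pres}, the map $\partial_1$ kills $I\oplus E^-$ and sends $E^+$ isomorphically onto $M_d$. We define the form on $M_d$ by
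$$\langle\partial_1v,\partial_1v'\rangle:=\langle D_1v,v'\rangle\qquad(v,v'\in E^+).$$
It is positive definite and $G_c$-invariant. The operator $\partial_1^*\partial_1$ equals $D_1$ on $E^+$ and vanishes on $I\oplus E^-$. It follows that $\square_0=\partial_1\partial_1^*=D_0$ on $M_d$.

The operator $\square_1=\partial_2\partial_2^*+\partial_1^*\partial_1$ preserves the three summands. On $E^+$ it equals $D_1$. On $E^-$ it is zero, and hence it is at least $D_1$. On $I$ it equals $\partial_2\partial_2^*$, which is positive definite there and commutes with $D_1$. Let $v\in I$ be a common eigenvector, say
$$\partial_2\partial_2^*v=av\quad(a>0),\qquad D_1v=bv.$$
Then $w:=\partial_2^*v$ is non-zero and $\partial^*w=0$. Hence $\square_2w=\partial_2^*\partial_2w=aw$, and $D_2w=bw$. Now \eqref{eq:two} gives $a\ge b$. Thus $\square_1\ge D_1$ on $I$ as well, which proves \eqref{eq:ind} for $d$.
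\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:van}]
By Proposition \ref{prop:metric} and Lemma \ref{lem:boch}, we have $\square_p\ge D_p$ on $\wedge^pV\otimes M$ for all $p$. The Koszul complex is finite-dimensional in each degree, so $H_p(M)\cong\ker\square_p$ as graded $G$-modules. On this kernel we get $D_p\le0$.
\end{proof}

\begin{rem}
Let $V$ be an arbitrary representation, and let $e$ be an upper bound for the eigenvalues of $\tau$ on $\wedge^2V$. Theorem \ref{thm:van} remains true if $\ka d$ is replaced by $\ka d+e\binom d2$, both in its statement and in the definition of $M$. Indeed, the only change in the proof is that $\tau_{t,t'}$ becomes $\tau_{t,t'}-e$ in Lemma \ref{lem:boch}.
\end{rem}

\section{Kostka polynomials attached to gradings}
Until Theorem \ref{thm:char}, we continue to assume the Casimir inequality. By Lemma \ref{lem:cas}, all results apply to $\theta$-representations.

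For $\la,\mu\in\bX^+$ and $d>0$, we put
$$\nu_d(\mu,\la):=[(\bM^\ka_\la)_d:L_\mu],\qquad\text{where}\quad\ka=\frac{\cc(\mu)-\cc(\la)}d.$$

\begin{prop}\label{prop:wall}
The module $\bM^\ka_\la$ has a decreasing filtration $F^0\supset F^1\supset\cdots$, with $F^0=\bM^\ka_\la$ and $F^d$ concentrated in degrees $\ge d$, such that $F^0/F^1\cong M^\ka_\la$ and
$$F^d/F^{d+1}\cong\bigoplus_{\mu\,:\ \cc(\mu)=\cc(\la)+\ka d}M^\ka_\mu\langle d\rangle^{\oplus\nu_d(\mu,\la)}\qquad(d>0).$$
\end{prop}

\begin{proof}
Call $\cc(\mu)-\ka d$ the \emph{height} of $(\mu,d)$, and put $h:=\cc(\la)$. All constituents of $\bM^\ka_\la$ have height $\ge h$. Let $E_d$ be the sum of its isotypic components of degree $d$ and height $h$, so that $E_0=L_\la$. Let $F^d$ be the submodule generated by $\bigoplus_{j\ge d}E_j$. The quotient $F^d/F^{d+1}$ is generated by $E_d$, and its constituents of degree $>d$ have height $>h$. Therefore it is a quotient of
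$$N^d:=\bigoplus_\mu M^\ka_\mu\langle d\rangle^{\oplus[E_d:L_\mu]}.$$
It suffices to prove that $f:=\gch\bM^\ka_\la-\sum_{d\ge0}\gch N^d$ is zero.

Let $\Sigma$ be the set of pairs of height $\le h$. The part of $N^d$ of height $\le h$ is its degree $d$ part, which is isomorphic to $E_d$. So the coefficients of $f$ at the elements of $\Sigma$ vanish.

On the other hand, the constituents of $H_\bullet(N^d)$ lie in $\Sigma$ by Theorem \ref{thm:van}. The same holds for $H_\bullet(\bM^\ka_\la)$. Indeed, in any bounded range of degrees $\bM^\ka_\la$ agrees with $M^{\ka-\epsilon}_\la$ for small $\epsilon>0$ (Lemma \ref{lem:step}), and Theorem \ref{thm:van} applies to the latter module. By \eqref{eq:euler}, $f$ is a combination of the elements $q^d\,\gch P_\mu$ with $(\mu,d)\in\Sigma$. Lemma \ref{lem:uniq} now gives $f=0$.
\end{proof}

\begin{thm}\label{thm:slope}
We have $n_d(\mu,\la)=\nu_d(\mu,\la)\ge0$. Moreover, let $-\infty\le\ka<\ka'<\infty$.
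\begin{enumerate}
\item The series $[M^\ka_\la:L_\mu]_q$ is the part of the sum \eqref{eq:chain} over the chains whose slopes all exceed $\ka$.
\item For each $N$, the truncation of $M^\ka_\la$ to degrees $\le N$ has a finite filtration by truncations of modules $M^{\ka'}_\mu\langle d\rangle$. Their graded multiplicities are given by the part of \eqref{eq:chain} over the chains whose slopes all lie in $(\ka,\ka']$.
\end{enumerate}
\end{thm}

\begin{proof}
We work in degrees $\le N$. By Lemma \ref{lem:step}, the surjection $M^\ka_\la\to M^{\ka'}_\la$ is a composite of finitely many surjections $\bM^t_\la\to M^t_\la$ with $\ka<t\le\ka'$. Proposition \ref{prop:wall} describes their kernels. So $M^\ka_\la$ is filtered by $M^{\ka'}_\la$ together with $\nu_d(\mu,\la)$ copies of $M^t_\mu\langle d\rangle$, for each pair $(\mu,d)$ whose slope $t$ relative to $\la$ lies in $(\ka,\ka']$.

Since $d>0$, induction on $N$ applies to each $M^t_\mu$ with $t<\ka'$. It filters this module according to the convex chains from $\mu$ with slopes in $(t,\ka']$. This proves 2), with $\nu$ in place of $n$.

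Only finitely many weights are involved for given $\la$ and $N$. So for $\ka'\gg0$ all the subquotients are shifts of the modules $L_\mu$, and we obtain 1), again with $\nu$ in place of $n$. For $\ka=-\infty$ this says that the numbers $\nu$ satisfy \eqref{eq:chain}. Hence $\nu=n$.
\end{proof}

We put $M_\la:=M^0_\la$. Let $M^\flat_\la$ be the module $M^0_{\la^*}$ defined with $-s$ in place of $s$. Note that the value at $\mu^*$ of the function $\cc$ attached to $-s$ is $\cc(\mu)$.

\begin{cor}\label{cor:kostka}
The solution of \eqref{eq:LS} is given by
$$K^+_{\mu,\la}=[M_\la:L_\mu]_q,\qquad K^-_{\mu,\la}=[M^\flat_\la:L_\mu^*]_q,$$
and by $\Lambda_{\mu,\la}=[\bM^0_\la:L_\mu]_q$ when $\cc(\mu)=\cc(\la)$. We have $K^\pm_{\mu,\la}\in\Z_{\ge0}[q]$ and $\Lambda_{\mu,\la}\in\Z_{\ge0}[\![q]\!]$.
\end{cor}

\begin{proof}
A convex chain consists of a chain with negative slopes, followed by at most one step of slope zero, followed by a chain with positive slopes. Summing over these three parts separately writes $\Omega$ as a product of three matrices of the shape required in Lemma \ref{lem:LS}. By uniqueness and Theorem \ref{thm:slope}, we obtain the formulas for $K^+$ and $\Lambda$.

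We have $\Omega_{\mu,\la}=\Omega_{\la^*,\mu^*}$. Hence the solution of \eqref{eq:LS} for $-s$ is obtained from the solution for $s$ by transposing the equation and dualizing the labels. This gives the formula for $K^-$.

Let $g\in S^G$ be homogeneous of degree $d>0$. The subspace $gL_\la\subset P_\la$ has type $(\la,d)$, which has slope zero. So $g$ annihilates $M_\la$. By Hilbert's finiteness theorem, $\Hom_G(L_\mu,P_\la)$ is a finitely generated $S^G$-module. Hence $\Hom_G(L_\mu,M_\la)$ is finite-dimensional, and $K^+_{\mu,\la}$ is a polynomial. The same argument applies to $M^\flat_\la$.
\end{proof}

The second assertion of the next corollary is the analogue of the orthogonality relation that defines a Kostka system in \cite{Kat15,Kat24}.

\begin{cor}\label{cor:orth}
We have $\mathrm{ext}^\bullet(M_\la,M_\mu)=0$ if $\cc(\la)<\cc(\mu)$, and
$$\mathrm{Tor}^S_\bullet(M_\la,M^\flat_\mu)^G=0\qquad\text{if}\quad\cc(\la)\ne\cc(\mu).$$
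\end{cor}

\begin{proof}
By Theorem \ref{thm:van}, $M_\la$ has a resolution by sums of shifts of modules $P_\eta$ with $\cc(\eta)\le\cc(\la)$. If $\cc(\la)<\cc(\mu)$, then for such $\eta$ the module $L_\eta$ does not occur in $M_\mu$, and $L_\eta^*$ does not occur in $M^\flat_\mu$. This proves both assertions when $\cc(\la)<\cc(\mu)$. When $\cc(\la)>\cc(\mu)$, we resolve $M^\flat_\mu$ instead.
\end{proof}

We next compare our modules with the geometric ones of \cite{Bro93,Pan10,FI18}. Fix $\la$ and $\ka$, and put $x:=\la+\rho+s$. Let $V^-\subset V$ be the sum of the weight spaces whose weights $\gamma$ satisfy $(x,\gamma)\le\ka$. It is $B$-stable because $x$ is dominant. Put $V^+:=V/V^-$, and define $\mathcal P$ by
$$\prod_\gamma(1-qe^\gamma)^{-1}=\sum_\beta\mathcal P(\beta)\,e^\beta,$$
where $\gamma$ runs over the weights of $V^+$ with multiplicity. For a $B$-module $N$, let $\mathcal E(N)$ be the associated sheaf on $G/B$.

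\begin{prop}\label{prop:geom}
Assume that
\begin{equation}\label{eq:far}
\cc(\la+\beta)\le\cc(\la)+\ka p\quad\text{for every }p>0\text{ and every weight }\beta\text{ of }\wedge^pV^-.
\end{equation}
Then $H^i(G/B,\mathcal E(\Sym\,V^+\otimes\C_\la))$ is isomorphic to $M^\ka_\la$ for $i=0$, and it vanishes for $i>0$. In particular,
\begin{equation}\label{eq:part}
[M^\ka_\la:L_\mu]_q=\sum_{w\in W}(-1)^{\ell(w)}\,\mathcal P\bigl(w(\mu+\rho)-\la-\rho\bigr).
\end{equation}
\end{prop}

\begin{proof}
Call a pair $(\mu,d)$ \emph{low} if $d>0$ and $\cc(\mu)\le\cc(\la)+\ka d$. Let $\mathcal T$ be the triangulated subcategory of the bounded derived category of modules that is generated by the $P_\mu\langle d\rangle$ with $(\mu,d)$ low. Put
$$Y:=R\Gamma(G/B,\mathcal E(\Sym\,V^+\otimes\C_\la)).$$
By the Borel--Weil--Bott theorem, if $L_\mu$ occurs in $H^\bullet(G/B,\mathcal E(N))$, then $\cc(\mu)=\cc(\gamma)$ for some weight $\gamma$ of $N$.

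A weight $\beta$ of $\Sym^dV^+$ with $d>0$ satisfies $\cc(\la+\beta)\ge\cc(\la)+(x,\beta)>\cc(\la)+\ka d$. So the cohomology of $Y$ has no low constituent. The same is true for $M^\ka_\la$ by definition. Hence there are no non-zero morphisms from objects of $\mathcal T$ to $Y$ or to $M^\ka_\la$.

The Koszul resolution $\wedge^\bullet V^-\otimes S$ of $\Sym\,V^+$ gives a morphism $P_\la\to Y$, whose cone lies in $\mathcal T$ by \eqref{eq:far}. The cone of $P_\la\to M^\ka_\la$ lies in $\mathcal T$ by Theorem \ref{thm:van}. Therefore each of these two morphisms factors uniquely through the other one, and uniquely through itself. It follows that $Y\cong M^\ka_\la$. Taking the Euler characteristic gives \eqref{eq:part}.
\end{proof}

\begin{rem}
Let $C$ be $\frac12\dim V$ times the maximum of $|\gamma|^2$ over the weights $\gamma$ of $V$. Condition \eqref{eq:far} holds if every non-zero weight $\gamma$ of $V^-$ satisfies $(x,\gamma)\le\ka-C$. For the cyclic quiver, take $\ka=0$ and $x$ whose coordinates at the different vertices interlace with large gaps. Then \eqref{eq:part} is the partition function formula of \cite{FI18}.
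\end{rem}

We now drop the assumption on $V$ and prove the converse.

\begin{thm}\label{thm:char}
Let $G$ be a non-trivial semisimple group, and let $V=L_\omega$ have finite kernel. The following are equivalent:
\begin{enumerate}
\item for some invariant form, all slope multiplicities are non-negative;
\item for some invariant form, $V$ satisfies the Casimir inequality;
\item there is a simple Lie algebra $\g$ with a $\Z/m$-grading such that $\Lie G\cong[\g_0,\g_0]$ and $V\cong\g_1$.
\end{enumerate}
\end{thm}

\begin{proof}
The implication 2) $\Rightarrow$ 1) is Theorem \ref{thm:slope}. Assume 3). The center of $\g_0$ acts on $V$ by scalars, and it contributes a non-negative scalar to the operator $\tau$ of $\g_0$. So Lemma \ref{lem:cas} gives 2).

Assume 1). By \eqref{eq:split}, $\tau$ acts on a copy of $L_\mu$ in $V\otimes V$ by
$$\tau_\mu:=\cc(\mu)-2\cc(\omega)+\cc(0).$$
The chain $0,\omega,\mu$ with $d_1=d_2=1$ is convex exactly when $\tau_\mu>0$. We have $n_1(\mu,\la)=[V\otimes L_\la:L_\mu]$. So if $\tau_\mu>0$, the coefficient of $q^2$ in \eqref{eq:chain} for $\la=0$ gives
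$$n_2(\mu,0)=[\Sym^2V:L_\mu]-[V\otimes V:L_\mu]=-[\wedge^2V:L_\mu].$$
Hence $L_\mu$ does not occur in $\wedge^2V$, which proves 2).

It remains to prove 2) $\Rightarrow$ 3). Let $\{\alpha_i\}$ be the simple roots, and put $I:=\{i\mid(\omega,\alpha_i)>0\}$. This set meets every simple factor of $G$. Let $v\in V$ be a highest weight vector, and let $f_i$ be a root vector for $-\alpha_i$. For $i\in I$, the element $v\wedge f_iv$ is a highest weight vector of weight $2\omega-\alpha_i$ in $\wedge^2V$. Since $(\rho,\alpha_i)=\frac12|\alpha_i|^2$, we have $\tau_{2\omega-\alpha_i}=|\omega|^2-2(\omega,\alpha_i)$. Thus
\begin{equation}\label{eq:short}
|\omega|^2\le2(\omega,\alpha_i)\qquad(i\in I).
\end{equation}
Write $\omega=\sum_lb_l\alpha_l$. All $b_l$ are positive, because a non-zero dominant weight of a simple group has positive coefficients. From $|\omega|^2=\sum_{i\in I}b_i(\omega,\alpha_i)$ and \eqref{eq:short}, we get $\sum_{i\in I}b_i\le2$.

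Suppose first that two distinct nodes $i,j\in I$ lie in one simple factor. Let $\beta$ be the sum of the simple roots along the path from $i$ to $j$. Then $\langle\beta,\alpha_l^\vee\rangle\le1$ for $l\in\{i,j\}$, and $\langle\beta,\alpha_l^\vee\rangle\le0$ for all other $l$. So $\omega-\beta$ is dominant, and hence $b_i,b_j\ge1$. This forces $b_i=b_j=1$ and $I=\{i,j\}$, so $\Lie G$ is simple. The dominant weight $\omega-\beta$ has a vanishing coefficient, so $\omega=\beta$. Since $\beta$ is now dominant and pairs positively with $\alpha_i^\vee$ and $\alpha_j^\vee$, the path is the whole Dynkin diagram and all its bonds are simple. Thus $V$ is the adjoint representation of type $\mathsf A$, and 3) holds with $m=1$.

Otherwise, $I$ contains exactly one node of each simple factor. Put $t:=\min_{i\in I}(\omega,\alpha_i)$. We rescale the inner product of weights on each factor by a constant $\le1$, so that $(\omega,\alpha_i)=t$ for all $i\in I$. The inequality $|\omega|^2\le2t$ is preserved. We adjoin a vector $z$ orthogonal to all weights, with $|z|^2=2t-|\omega|^2$, and put $\alpha_0:=z-\omega$. Then $|\alpha_0|^2=2t$, and for $i\in I$ we have
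$$\frac{2(\alpha_i,\alpha_0)}{|\alpha_0|^2}=-1,\qquad\frac{2(\alpha_0,\alpha_i)}{|\alpha_i|^2}=-\langle\omega,\alpha_i^\vee\rangle.$$
For $i\notin I$ both numbers are zero. So $\alpha_0$ and the $\alpha_i$ define an indecomposable generalized Cartan matrix whose symmetrization is positive semidefinite. It is therefore of finite or affine type (\cite[Chapter 4]{Kac}).

In the finite case, we grade the corresponding simple Lie algebra by minus the coefficient of $\alpha_0$, and reduce the degrees modulo a large $m$. Then $[\g_0,\g_0]\cong\Lie G$, and $\g_1$ is irreducible with highest weight $\omega$.

In the affine case we use \cite[Theorem 8.6 and Proposition 8.6]{Kac}. They attach to a node $0$ of an affine diagram a periodically graded simple Lie algebra, in which $\g_0$ is semisimple with the diagram obtained by deleting that node, and $\g_{-1}$ is irreducible with highest weight the restriction of $-\alpha_0$. Reversing the grading gives 3).
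\end{proof}

\section{Examples}
In the examples we take $s=0$.

\subsection{Harmonic polynomials}
We have $\cc(\mu)>\cc(0)$ for every non-zero $\mu\in\bX^+$. So $\bM^0_0=S$, and $M_0$ is the quotient of $S$ by the invariants of positive degree. Thus $K^+_{\mu,0}$ is the graded multiplicity of $L_\mu$ in the harmonic polynomials. Proposition \ref{prop:wall} gives $\gch S=\gch M_0\cdot\mathrm{gdim}\,S^G$, which says that $S$ is free over $S^G$. This is the freeness theorem of \cite{KR71,Vin76}, and it is the case $\la=0$, $\ka=0$ of that proposition.

\subsection{The adjoint representation}
Let $V=\Lie G$, let $r$ be the rank of $G$, and let $R$ be its set of roots. By the Weyl integration formula, $\Omega_{\mu,\la}$ is $(1-q)^{-r}$ times the pairing of the characters of $L_\la$ and $L_\mu$ with respect to the weight
$$\frac1{|W|}\prod_{\alpha\in R}\frac{1-e^\alpha}{1-qe^\alpha}.$$
The Hall--Littlewood polynomials are orthogonal for this pairing (\cite[\S10]{Mac00}). The coefficient of the one indexed by $\la$ in the character of $L_\mu$ is Lusztig's $q$-analogue $m_\mu^\la(q)$ (\cite{Kat82}). For $\mu\neq\la$, it vanishes unless $\mu$ dominates $\la$, and in that case $\cc(\mu)>\cc(\la)$. So Lemma \ref{lem:LS} gives
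$$K^\pm_{\mu,\la}=m_\mu^\la(q).$$
By Theorem \ref{thm:slope}, $m^\la_\mu(q)$ is a sum over convex chains of positive slopes, with non-negative weights.

For $G=\mathop{SL}(3)$, normalize the form by $|\alpha|^2=2$. Let $\vartheta$ be the highest root, and let $\varpi_1,\varpi_2$ be the fundamental weights. The values of $\cc$ at $0,\vartheta,3\varpi_i,2\vartheta$ are $1,4,7,9$. The non-zero slope multiplicities of positive slope among these weights are all equal to $1$, and they are as follows:
\begin{center}
\begin{tabular}{c|cccccc}
step&$0\to\vartheta$&$0\to\vartheta$&$\vartheta\to3\varpi_i$&$3\varpi_i\to2\vartheta$&$\vartheta\to2\vartheta$&$\vartheta\to2\vartheta$\\\hline
$d$&$1$&$2$&$1$&$1$&$1$&$2$\\
slope&$3$&$3/2$&$3$&$2$&$5$&$5/2$
\end{tabular}
\end{center}
The only contributing chain from $0$ to $3\varpi_i$ has slopes $(\frac32,3)$, which gives $m^0_{3\varpi_i}=q^3$. The contributing chains from $0$ to $2\vartheta$ have slopes $(3,5)$, $(\frac32,5)$ and $(\frac32,\frac52)$, which gives $m^0_{2\vartheta}=q^2+q^3+q^4$.

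\subsection{Binary forms}\label{ss:quartic}
Let $G=\mathop{SL}(2)$, and identify $\bX^+$ with $\Z_{\ge0}$. For $V=L_n$, inequality \eqref{eq:short} reads $n\le4$. So the slope multiplicities of binary forms of degree $n\ge5$ are not all non-negative.

The case $n=4$ comes from the outer involution of $\mathfrak{sl}(3)$. For $\ka=0$ the weights of $V^-$ are $0,-2,-4$, and condition \eqref{eq:far} holds exactly when $\la\ge2$. Hence
$$K^+_{\mu,\la}=\sum_{a,b\ge0,\ 4a+2b=\mu-\la}q^{a+b}\qquad(\la\ge2).$$
Modulo invariants, the covariants of a binary quartic have the classical basis $f^iH^jT^\epsilon$ with $i,j\ge0$ and $\epsilon\in\{0,1\}$. Here $f,H,T$ have degrees $1,2,3$ and orders $4,4,6$. So $K^+_{\mu,0}$ is given by the same sum with the terms $b=1$ omitted, and \eqref{eq:part} fails for $\la=0$. There is no covariant of order two, so $M_1=M_0\otimes L_1$, and
$$K^+_{\mu,1}=K^+_{\mu-1,0}+K^+_{\mu+1,0}\qquad(\mu\text{ odd}).$$

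\end{document}
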